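# Model-free reinforcement learning is minimax optimal at every accuracy, even on a single trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a discounted Markov decision process (MDP) with $n$ state–action pairs and effective horizon $H$, observed along one trajectory. We give an algorithm with $\tilde O(n)$ memory that finds an $\varepsilon$-optimal policy from $\tilde O(H^3/(\mu\varepsilon^2)+\tau)$ transitions, in time of the same order, for every $\varepsilon\in(0,H]$. Here $\mu$ is the least stationary probability of a pair and $\tau$ is the maximal hitting time. Neither needs to be known, and both terms are necessary even with unlimited memory.

With a generative model, the algorithm uses $\tilde O(nH^3/\varepsilon^2)$ samples and time for every $\varepsilon$, closing the gap between model-free and model-based methods. It also attains the optimal span-based rate for average-reward MDPs, and solves an explicitly given MDP in time $\tilde O(\mathrm{nnz}(P)+nH)$.

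## 1. Introduction

Qu and Wierman [1] asked how fast Q-learning converges on a single trajectory. The underlying question is whether a learner that keeps only tables of values can be as efficient as one that stores a model. Ordinary Q-learning cannot, since its horizon dependence is $H^4$ rather than $H^3$ [3]. Variance reduction achieves $H^3$, but previous bounds carry extra terms that dominate at moderate accuracy or under slow mixing. We remove these terms.

### 1.1 Setting

The MDP has a finite state space $S$ and $n$ state–action pairs. Taking action $a$ at $s$ produces a reward $R\in[0,1]$ and a next state $s'$ from a fixed joint law. The mean reward is $r(s,a)$ and the law of $s'$ is $P_{sa}$. The discount factor is $\gamma\in(0,1)$, and we write $\beta=1-\gamma$ and $H=1/\beta$. Output policies are stationary and deterministic. Vector inequalities are entrywise, and $\operatorname{sp}(V)=\max V-\min V$.

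Call $(V,\pi)$ an **$\varepsilon$-solution** if
$$V-\varepsilon\le V^\pi\le V^*\le V .$$

We consider two ways of obtaining data.

- A **generative model** returns an independent sample $(R,s')$ for any requested pair.
- A **single trajectory** starts anywhere and follows a fixed behavior policy $\pi_b$ with $\pi_b(a|s)>0$. Its state kernel $p$ is irreducible, with stationary law $\nu$. It may be periodic or nonreversible.

For a trajectory, define
$$\mu=\min_{s,a}\nu(s)\pi_b(a|s),\qquad \operatorname{hit}(x,y)=\mathbb E_x\min\{t\ge0:s_t=y\},\qquad \tau=\max_{x,y}\operatorname{hit}(x,y).$$
For an aperiodic chain, $\tau=\tilde O(t_{\rm mix}/\mu)$.

The notation $\tilde O$ hides polylogarithmic factors in the problem parameters and $1/\delta$. Following [9], *model-free* means using $\tilde O(n)$ words of memory. Time counts arithmetic operations.

### 1.2 Results

For $0<\varepsilon\le H$, put
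$$N=\frac{H^2\,(1+\operatorname{sp}(V^*)+\varepsilon)}{\varepsilon^2},\qquad\text{so that}\qquad H\le N\le \frac{3H^3}{\varepsilon^2}.$$

**Theorem 1 (single trajectory).** There is a model-free algorithm that, for every $\varepsilon\in(0,H]$ and $\delta\in(0,1)$, with probability at least $1-\delta$ returns an $\varepsilon$-solution using
$$\tilde O\Big(\frac N\mu+\tau\Big)\le\tilde O\Big(\frac{H^3}{\mu\varepsilon^2}+\tau\Big)$$
transitions and time. It needs no knowledge of $\pi_b$, $\mu$, $\tau$ or $\operatorname{sp}(V^*)$.

**Theorem 2 (generative model and planning).** Let $\varepsilon\in(0,H]$. With probability at least $1-\delta$, an $\varepsilon$-solution can be computed

- (a) from a generative model, with $\tilde O(nN)\le\tilde O(nH^3/\varepsilon^2)$ samples and time and $O(n\log 2H)$ memory;
- (b) from explicitly given $P$ and $r$, in time $\tilde O(\mathrm{nnz}(P)+nH)$, where $\mathrm{nnz}$ counts nonzero entries.

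**Corollary 3 (average reward).** Let the MDP be weakly communicating with optimal bias $h^*$, and put $\sigma=\max\{1,\operatorname{sp}(h^*)\}$. For every $\varepsilon\in(0,1]$, a model-free algorithm that does not know $\sigma$ finds a policy with $\varepsilon$-optimal gain, with probability at least $1-\delta$. It uses $\tilde O(n\sigma/\varepsilon^2)$ samples and time with a generative model. On a trajectory as above, it uses $\tilde O(\sigma/(\mu\varepsilon^2)+\tau)$.

The worst-case rates $nH^3/\varepsilon^2$ and $n\sigma/\varepsilon^2$ match known lower bounds [5, 11]. Section 7 gives a matching lower bound for Theorem 1. The same budgets also suffice to estimate $Q^*$ within $2\varepsilon$: average $R+\gamma V(s')$ over $\tilde O(N)$ further samples per pair and apply Hoeffding's inequality.

### 1.3 Previous results

The table lists model-free bounds, omitting logarithms. Its first four bounds concern estimation of $Q^*$.

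| Setting | Previous bound | This paper |
|---|---|---|
| Discounted, trajectory | $t_{\rm mix}H^5/(\mu^2\varepsilon^2)$, Qu–Wierman [1] | $H^3/(\mu\varepsilon^2)+\tau$ |
| | $H^4/(\mu\varepsilon^2)+Ht_{\rm mix}/\mu$, Li et al. [3] | |
| | $H^3/(\mu\min\{1,\varepsilon^2\})+Ht_{\rm mix}/\mu$, Li et al. [2] | |
| | $H^4/(\mu\varepsilon^2)+{}$a hitting time, $\varepsilon\le1$, Peng [4] | |
| Discounted, generative | $nH^3/\varepsilon^2+nH^2$, Jin et al. [9], after [7, 8] | $nH^3/\varepsilon^2$ |
| Explicit MDP (time) | $\mathrm{nnz}(P)+nH^2$, Jin et al. [9] | $\mathrm{nnz}(P)+nH$ |
| Average, generative | $n\sigma^2/\varepsilon^2$, Lee–Bravo–Cominetti [13] | $n\sigma/\varepsilon^2$ |
| | $n\sigma/\varepsilon^2+n\chi^2/\varepsilon$, Zurek–Chen [14] | |
| Average, trajectory | $\sigma^2/(\mu\varepsilon^2)+t_{\rm cov}\sigma/\varepsilon$, Lee–Ryu–Aggarwal [15] | $\sigma/(\mu\varepsilon^2)+\tau$ |

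Here $t_{\rm cov}\ge\tau$ is a cover time, and $\chi$ is a condition number that is not bounded in terms of $\sigma$.

For evaluating a fixed policy, Peng [16] obtained $H^3$ dependence with an additive hitting time. For control, the optimal rates over the full accuracy range were known only for methods that store an empirical model [6, 12]. Whether model-free methods can match them is asked in [9] for discounted MDPs and discussed in [14] for average reward. Theorem 2(b) also improves the planning bound $\tilde O(n|S|+n\sqrt{|S|}H)$ and is incomparable with interior-point bounds; see [10] for both.

### 1.4 Ideas

We use reference values and error halving [7, 8], a total-variance bound [5], and limited movement per iteration with telescoping estimates [9]. The main additional steps are these.

1. **Dyadic estimates.** We write the current iterate as a sum of increments over dyadic blocks of iterations, as in a Fenwick tree. A block of length $\ell$ receives only $\tilde O(\ell)$ samples per pair.
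2. **A computable potential.** These estimates can be very inaccurate at individual pairs. However, we approach $V^*$ from above, so every past iterate satisfies the Bellman inequality for every action. This lets a quadratic potential absorb the errors. The same potential selects the output policy.
3. **Local clocks.** On a trajectory, waiting for every state in every iteration would cost a factor $H$ on $\tau$. We learn a small sketch of the commute-time metric and let distant states be many iterations apart.

Lemma 10 uses a hitting-time reversal identity that Peng [4, 16] also uses to obtain additive hitting-time bounds. Shifted grids and local synchronization barriers are standard tools from geometric and distributed algorithms.

## 2. Preliminaries

For a function $f$ on pairs, let
$$J^\pi_f(s)=\mathbb E_s^\pi\sum_{t\ge0}\gamma^tf(s_t,a_t),\qquad J_f^*=\min_\pi J_f^\pi .$$
The map $f\mapsto J^\pi_f$ is linear and monotone, and $J^\pi_1=H$. By telescoping,
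$$f(s,a)=U(s)-\gamma P_{sa}U\quad\Longrightarrow\quad J^\pi_f=U. \tag{1}$$

Throughout,
$$\iota=\Big\lceil C_0\log\frac{2n\Theta H}{\varepsilon\delta}\Big\rceil ,$$
where $\Theta=H$ for Theorem 2 and $\Theta\ge H$ is a budget in Section 5. The absolute constant $C_0$ is sufficiently large. Other absolute constants, written $C,c_1,c_2,\dots$, do not depend on $C_0$, so $\iota$ may be assumed to exceed any of them.

**Lemma 4 (penalized mean).** Let $X_1,\dots,X_M$ be independent copies of $X$, with $|X|\le b$. For $0<\theta\le1$, set
$$\hat X=\frac1M\sum_i\Big(X_i-\frac{\theta X_i^2}{b}\Big).$$
If $\xi\ge 5b\iota/(\theta M)$, then with probability at least $1-2e^{-\iota}$,
$$\mathbb EX-2\theta\,\mathbb EX^2/b-\xi\le\hat X\le\mathbb EX+\xi .$$

*Proof.* Each summand has absolute value at most $2|X_i|$. Bernstein's inequality and AM–GM give, with the stated probability,
$$|\hat X-\mathbb E\hat X|\le\sqrt{\frac{8\iota\,\mathbb EX^2}{M}}+\frac{8b\iota}{3M}\le\frac{\theta\,\mathbb EX^2}b+\frac{5b\iota}{\theta M}.$$
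Finally, $\mathbb E\hat X=\mathbb EX-\theta\,\mathbb EX^2/b$. ∎

## 3. The core routine

The routine **Raise** takes known costs $c(s,a)\ge0$. It builds an integer lower bound on $J_c^*$ and a policy whose cost is close to that bound.

Let $L$ be the least positive integer with $2^L\ge256LH$, and set
$$K=2^L,\qquad \lambda=\frac1{96L},\qquad\theta=\frac\lambda{24},\qquad m=\lceil5L\iota/\theta\rceil .$$
Then $L=O(\log2H)$, $L\le\iota$, and $K\le512LH$.

The routine also takes **delays** $d(s,s')\in\{0,1,2,4,8,\dots\}$, fixed in advance. Write $\bar d(s,a)=\sum_{s'}P_{sa}(s')d(s,s')$. With a generative model we take $d=0$.

### 3.1 Definition

Each state performs rounds $k=0,\dots,K-1$ and produces labels $Y_0(s)=0,Y_1(s),\dots,Y_K(s)$, with increments in $\{0,1\}$.

Put $k_j=2^j\lfloor k/2^j\rfloor$. For $k<K$, the intervals $[k_{j+1},k_j)$ with $0\le j<L$ partition $[0,k)$, and each is empty or has length $2^j$. Let $\mathcal D(k)$ be the set of nonempty ones.

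For $k\ge1$, let $\ell_k$ be the largest power of two dividing $k$, and put $I_k=[k-\ell_k,k)$. Every member of $\mathcal D(k)$ equals $I_v$ for some $v\le k$. Set $\ell_0=1$. Then $\sum_{k<K}\ell_k\le KL$.

For $I=[u,v)$, define $D_I=Y_v-Y_u$ and
$$x_I(s,s')=D_I(s')-D_I(s),\qquad \tilde x_I(s,s')=Y_{\max\{u,\,v-d(s,s')\}}(s')-Y_u(s')-D_I(s).$$
Both quantities lie in $[-|I|,|I|]$, and $0\le x_I-\tilde x_I\le d$.

**Round $k$ at state $s$.**

1. For each action $a$, take $m\ell_k$ fresh samples $s'\sim P_{sa}$. If $k\ge1$, let $E_{I_k}(s,a)$ be the penalized mean of $\tilde x_{I_k}(s,s')$, with parameters $b=\ell_k$ and $\theta$. The samples of round 0 are discarded.
2. Compute
$$\hat g_k(s,a)=c(s,a)-\beta Y_k(s)+\gamma\sum_{I\in\mathcal D(k)}E_I(s,a),$$
and let $a_k(s)$ minimize it.
3. If the minimum is at least 2, set $Y_{k+1}(s)=Y_k(s)+1$. Otherwise set $Y_{k+1}(s)=Y_k(s)$ and call the round **blocked**.

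**Output.** Let
$$B_{k,j}(s)=(k-k_j)-\big(Y_k(s)-Y_{k_j}(s)\big)\in[0,2^j-1]$$
be the number of blocked rounds in $[k_j,k)$. For $0\le k\le K$, define a potential and a score:
$$\Phi_k=\sum_{j=1}^L2^{-j}B_{k,j}^2\in[0,2K],\qquad \Psi_k=k-Y_k+\lambda\Phi_k .$$
For each $s$, take the least $k<K$ that maximizes $\Psi_{k+1}(s)$, and set $\pi(s)=a_k(s)$. Return $(Y_K,\pi)$.

**Resources.** Each pair uses at most $mKL=\tilde O(H)$ samples. It stores a running sum and its latest estimate of each dyadic length. Each state stores its best score, the corresponding action, and its labels at the last four multiples of each power of two. The memory is $O(nL)$.

### 3.2 Analysis

Assume that the function $\tilde x_{I_k}(s,\cdot)$ is determined before its samples are drawn. This holds when all states perform their rounds in lockstep, and we verify it for the trajectory schedule in Section 5.2.

Define the **slack**
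$$g_k(s,a)=c(s,a)+\gamma P_{sa}Y_k-Y_k(s).$$

**Proposition 5.** With probability at least $1-2nKe^{-\iota}$, both of the following hold.

- (a) For all $k\le K$ and all pairs, $g_k(s,a)\ge0$.
- (b) If $J_c^*<K$ entrywise, then $J^\pi_c\le Y_K+8H+4LJ^\pi_{\bar d}+6\lambda K$.

In particular, if also $J^\pi_{\bar d}\le2H$, then $J_c^\pi\le Y_K+K/8$.

*Proof.* When a pair $(s,a)$ is fixed, $P$ denotes expectation over $s'\sim P_{sa}$. For $k<K$,
$$g_k=c-\beta Y_k(s)+\gamma\sum_{I\in\mathcal D(k)}Px_I .$$
Put $q_k=\sum_{I\in\mathcal D(k)}P(x_I^2)/|I|$.

Apply Lemma 4 to every estimate with $\xi=1/L$, and take a union bound. The function $z\mapsto z-2\theta z^2/|I|$ is 2-Lipschitz on $[-|I|,|I|]$, so
$$Px_I-2\theta P(x_I^2)/|I|-2\bar d-1/L\le E_I\le Px_I+1/L .$$
Summing over at most $L$ intervals gives
$$g_k-2\theta\gamma q_k-2L\bar d-1\le\hat g_k\le g_k+1. \tag{2}$$
The rest of the proof is deterministic.

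**Step 1: slacks stay nonnegative.** We have $g_0=c\ge0$. Since labels never decrease,
$$g_{k+1}(s,a)\ge g_k(s,a)-\big(Y_{k+1}(s)-Y_k(s)\big).$$
By (2), the label of $s$ rises only when $g_k(s,a)\ge1$ for every $a$. This proves (a).

**Step 2: the potential controls $q_k$.** Fix $k<K$ and a pair $(s,a)$. Put $y_j=B_{k,j}(s')-B_{k,j}(s)$, so that $y_0=0$. For $I=[k_{j+1},k_j)$ we have $x_I=y_j-y_{j+1}$. Hence
$$q_k\le\sum_{j=0}^{L-1}2^{1-j}P(y_j^2+y_{j+1}^2)\le6\sum_{j=1}^L2^{-j}P(y_j^2). \tag{3}$$

Let $F=Y_k-Y_{k_j}$. Then $y_j=F(s)-F(s')$ and $g_k-g_{k_j}=\gamma PF-F(s)$. The *past* slack $g_{k_j}$ is nonnegative, so
$$\gamma Py_j=g_{k_j}-g_k-\beta F(s)\ge-g_k-\beta2^j. \tag{4}$$

Expand the squares in $\Phi_k$. By (3), (4), $g_k\ge0$ and $0\le B_{k,j}\le2^j$,
$$\begin{aligned}\gamma P\Phi_k-\Phi_k(s)&=\sum_{j=1}^L2^{-j}\big(\gamma P(y_j^2)+2B_{k,j}(s)\,\gamma Py_j\big)-\beta\Phi_k(s)\\&\ge\gamma q_k/6-2Lg_k-6\beta K.\end{aligned} \tag{5}$$

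**Step 3: a blocked round gives a Bellman inequality for the score.** Suppose round $k$ is blocked at $s$, and take $a=a_k(s)$. By (2), (5) and $\lambda=24\theta$,
$$\begin{aligned}g_k&\le3+2L\bar d+2\theta\gamma q_k\\&\le3+2L\bar d+\tfrac\lambda2\big(\gamma P\Phi_k-\Phi_k(s)\big)+\lambda Lg_k+3\lambda\beta K.\end{aligned}$$
Since $\lambda L\le1/2$ and $g_k\ge0$,
$$g_k-\lambda\big(\gamma P\Phi_k-\Phi_k(s)\big)\le6+4L\bar d+6\lambda\beta K .$$
The left side equals $c+\Psi_k(s)-\gamma P\Psi_k-\beta k$. Therefore
$$c+\Psi_k(s)-\gamma P\Psi_k\le\beta K+6+4L\bar d+6\lambda\beta K. \tag{6}$$

**Step 4: the selected round is blocked.** In an unblocked round, $k-Y_k(s)$ is unchanged, and each $B_{k,j}(s)$ is unchanged or reset to zero. So the score does not increase. In a blocked round, the score increases by at most $1+2\lambda L\le2$.

By (a) and (1), $Y_K\le J_c^*<K$. Thus $\Psi_K=K-Y_K>0=\Psi_0$.

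Let $\Psi^*=\max_{0\le k\le K}\Psi_k$, entrywise. The round $k$ selected at $s$ strictly increases the score. It is therefore blocked, and $\Psi^*(s)\le\Psi_k(s)+2$. Also $\Psi_k\le\Psi^*$ at every state. So (6) gives, at every pair $(s,\pi(s))$,
$$c+\Psi^*(s)-\gamma P\Psi^*\le\beta K+8+4L\bar d+6\lambda\beta K .$$
Apply $J^\pi$ and use (1):
$$J_c^\pi+\Psi^*\le K+8H+4LJ^\pi_{\bar d}+6\lambda K .$$
Since $\Psi^*\ge K-Y_K$, part (b) follows. The last assertion holds because $8H+8LH\le K/16$ and $6\lambda\le1/16$. ∎

## 4. Halving the error

Call $V$ an **upper solution** if $V\le H$ and
$$G(s,a):=V(s)-r(s,a)-\gamma P_{sa}V\ge0\quad\text{for all pairs.}$$
By (1), $J_G^\pi=V-V^\pi$. In particular, an upper solution satisfies $V\ge V^*\ge0$.

A **phase** with input $V$ and parameter $\alpha\in(0,H]$ has two steps.

1. Put $b=1+\operatorname{sp}(V)$, $\theta_0=\alpha/(128H)$ and $\xi=\alpha/(16H)$. For each pair, compute the penalized mean $\hat G$, with parameters $b$ and $\theta_0$, of $\lceil5b\iota/(\theta_0\xi)\rceil$ fresh samples of
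$$Z=V(s)-R-\gamma V(s').$$
Set $\underline G=\max\{\hat G-\xi,0\}$.
2. Put $\eta=2\alpha/K$. Run Raise with costs $c=\underline G/\eta$. Return $V^+=V-\eta Y_K$ and the policy $\pi$.

We will need the following condition on the delays:
$$J^\pi_{\bar d}\le2H\quad\text{for every policy }\pi. \tag{D}$$

**Lemma 6.** Let $V$ be an upper solution. With probability at least $1-2n(K+1)e^{-\iota}$:

- (a) $V^+$ is an upper solution, whatever the delays are.
- (b) If $V-V^*\le\alpha$ and (D) holds, then $(V^+,\pi)$ is an $\alpha/2$-solution.

*Proof.* We have $\mathbb EZ=G$. Writing $Z=\gamma(V(s)-V(s'))+\beta V(s)-R$ shows that $|Z|\le b$. We work on the events of Lemma 4 and Proposition 5. Then
$$0\le\underline G\le G,\qquad G-\underline G\le2\theta_0\,\mathbb EZ^2/b+2\xi . \tag{7}$$

For (a), note that $V^+\le V\le H$ and
$$V^+(s)-r(s,a)-\gamma P_{sa}V^+=G+\eta\big(\gamma P_{sa}Y_K-Y_K(s)\big)\ge\eta g_K\ge0 .$$

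For (b), we first bound the accumulated second moment of $Z$. Put $U=V-\min V$ and $X=U(s)-\gamma U(s')$. Then $|Z-X|\le1$ and
$$X^2=\gamma^2U(s')^2-U(s)^2+2U(s)X .$$
Hence
$$\mathbb EX^2\le\gamma P_{sa}(U^2)-U(s)^2+2\operatorname{sp}(V)(G+1).$$
By (1) and $J_G^\pi\le H$, we get $J^\pi_{\mathbb EX^2}\le4H\operatorname{sp}(V)$. Since $Z^2\le2X^2+2$, it follows that $J^\pi_{\mathbb EZ^2}\le8bH$ for every policy. Now (7) gives
$$J^\pi_{G-\underline G}\le16\theta_0H+2\xi H=\alpha/4 .$$

Moreover, $J_c^*\le(V-V^*)/\eta\le K/2$, so Proposition 5 applies:
$$V-V^\pi=J_G^\pi\le\eta J_c^\pi+\alpha/4\le\eta Y_K+\eta K/8+\alpha/4=\eta Y_K+\alpha/2 .$$
Thus $V^+-V^\pi\le\alpha/2$. ∎

The algorithm **Solve$(\varepsilon)$** starts from the upper solution $V\equiv H$. It runs phases with $\alpha=H,H/2,\dots$ and stops after the first phase with $\alpha/2\le\varepsilon$.

On the events of Lemma 6, its output is an upper solution. If (D) holds, the output is also an $\varepsilon$-solution. In that case every phase has $\alpha\ge\varepsilon$ and $b\le1+\operatorname{sp}(V^*)+\alpha$, so step 1 takes $O(\iota N)$ samples per pair.

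**Proof of Theorem 2.** Take $d=0$ and perform the rounds in lockstep. There are at most $1+\log_2(H/\varepsilon)$ phases, so the total failure probability is at most $\delta$. Each phase costs $\tilde O(n(N+H))=\tilde O(nN)$ samples and time. This proves (a).

For (b), replace step 1 by the exact computation $\underline G=G$, which takes $O(\mathrm{nnz}(P))$ time. After computing prefix sums of the rows of $P$, each sample for Raise takes logarithmic time. ∎

## 5. A single trajectory

### 5.1 The algorithm

We make successive **attempts** along the trajectory, with budgets $\Theta=H,2H,4H,\dots$. Within an attempt, time is counted from its start, and
$$T_0=\lceil\iota^2\Theta\rceil,\qquad\Delta=\iota^{10}\Theta/H,\qquad T_{\max}=\lceil\iota^{16}\Theta\rceil .$$
An attempt is abandoned if it reaches $T_{\max}$ transitions. It has three stages.

**Stage 1: build cells.** Observe $\iota^2$ consecutive windows of length $T_0$. Abandon the attempt if some window misses some state. Otherwise define $z(x)\in\mathbb R^{\iota^2}$ by
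$$z_i(x)=\log\frac{\text{visits to }x\text{ in window }i}{\text{visits to }x\text{ in window }1}.$$

For each scale $w\in\{1,2,4,\dots,K/2\}$, put $e_w=\iota^{-1}\sqrt{\Delta w/T_0}$. Consider the $\iota^2+1$ grids of half-open cubes of side $e_w$, shifted by
$$\frac{j\,e_w}{\iota^2+1}(1,\dots,1),\qquad j=0,\dots,\iota^2 .$$
The states whose vectors lie in one cube form a **cell of scale $w$**. We also declare $S$ to be a cell of scale $K$. Let $d(x,y)$ be the least scale of a cell containing both $x$ and $y$.

**Stage 2: solve.** Run Solve$(\varepsilon/2)$ with these delays, obtaining $(V,\pi)$. In step 1 of each phase, wait until every pair has supplied enough samples.

Raise is scheduled as follows. Let $\operatorname{clk}(s)$ be the number of rounds that $s$ has completed. A state with $\operatorname{clk}(s)=k<K$ is **ready** if
$$\operatorname{clk}(s')\ge w\big(\lfloor k/w\rfloor-1\big)\quad\text{whenever $s$ and $s'$ share a cell of scale $w$}. \tag{8}$$
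An observed transition from $(s,a)$ is used if $s$ is ready and $(s,a)$ still needs samples for its current round. Otherwise it is discarded. A state completes its round as soon as all its actions have enough samples.

**Stage 3: verify.** Run Solve$(\varepsilon/2)$ in the same way on the MDP that allows only the action $\pi(s)$ at $s$ and has rewards $1-R$. Its optimal value is $H-V^\pi$. Call the resulting vector $V'$. If $V+V'-H\le\varepsilon$, stop and return $(V,\pi)$. Otherwise begin the next attempt.

For the analysis, we imagine each attempt continued past its time limit.

### 5.2 The schedule is valid for any cells

A ready state stays ready until it completes its round. An unfinished state with the smallest clock is always ready. Since every pair is visited infinitely often, Raise terminates almost surely.

Suppose $s$ is ready for round $k\ge1$. Fix $s'$ and let $w=d(s,s')$.

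- If $w\ge\ell_k$, then $\tilde x_{I_k}(s,s')=-D_{I_k}(s)$, and no label of $s'$ is needed.
- If $w<\ell_k$, we need $Y_{k-w}(s')$ and $Y_{k-\ell_k}(s')$. Here $w$ divides $k$, so (8) gives $\operatorname{clk}(s')\ge k-w$. Both labels have therefore been computed. Applying (8) to the last round completed by $s'$ gives $\operatorname{clk}(s')\le k+2w$. So both labels are still stored, among the last four multiples of $w$ and of $\ell_k$ respectively.

Thus the whole function $\tilde x_{I_k}(s,\cdot)$ is determined at the stopping time when $s$ becomes ready. By the strong Markov property, the outcomes of subsequent visits to $(s,a)$ are i.i.d. and independent of the past. Hence Proposition 5 and Lemma 6 apply.

Each state belongs to $\tilde O(1)$ cells, and $d$ is computed by comparing lists of cells. In a cell of scale $w$, the quantity $\lfloor\operatorname{clk}(\cdot)/w\rfloor$ takes at most three values at any time. Keeping a count for each value lets us test (8) in $\tilde O(1)$ time. So the algorithm uses $\tilde O(n)$ memory and $\tilde O(1)$ amortized time per transition, plus $\tilde O(n)$ setup time per attempt.

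Call the budget **adequate** if $\Theta\ge N/\mu+\tau$. This implies $\Theta\ge H/\mu+\tau$. In Sections 5.3–5.5 we assume an adequate budget, and show that (D) holds and that the schedule is fast.

### 5.3 Local times and commute times

The commute time $\kappa(x,y)=\operatorname{hit}(x,y)+\operatorname{hit}(y,x)$ is a metric bounded by $2\tau$. For a time interval $W$, define the local time
$$\Lambda_W(x)=|\{t\in W:s_t=x\}|/\nu(x).$$
First-step analysis and the formula $1/\nu(y)$ for the mean return time give
$$(I-p)\operatorname{hit}(\cdot,y)=1-\mathbf 1_y/\nu(y). \tag{9}$$

For distinct $x,y$, write $\kappa=\kappa(x,y)$ and
$$\psi=\operatorname{hit}(\cdot,y)-\operatorname{hit}(\cdot,x)+\operatorname{hit}(y,x).$$
By (9) and the triangle inequality for hitting times,
$$0=\psi(y)\le\psi\le\psi(x)=\kappa,\qquad(I-p)\psi=\frac{\mathbf 1_x}{\nu(x)}-\frac{\mathbf 1_y}{\nu(y)}. \tag{10}$$

**Lemma 7.** Fix an interval $W$, states $x,y$, a pair $(s,a)$ and $\zeta\in(0,1]$. Each of the following fails with probability at most $2e^{-\iota}$:
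$$\Lambda_W(x)\le(1+\zeta)\Lambda_W(y)+2\iota\kappa(x,y)/\zeta, \tag{11}$$
$$|\{t\in W:(s_t,a_t)=(s,a)\}|\ge\mu\Lambda_W(s)/2-\iota. \tag{12}$$

*Proof.* By the Markov property we may assume that $W$ starts at 0. We may also assume $x\ne y$.

Let $f=1+\zeta\psi/\kappa\in[1,2]$. By (10), $pf=f$ outside $\{x,y\}$, and
$$\frac{pf(x)}{f(x)}=1-\frac{\zeta}{(1+\zeta)\kappa\nu(x)},\qquad\frac{pf(y)}{f(y)}=1+\frac\zeta{\kappa\nu(y)} .$$
Therefore
$$f(s_t)\exp\Big[\frac\zeta\kappa\Big(\frac{\Lambda_{[0,t)}(x)}{1+\zeta}-\Lambda_{[0,t)}(y)\Big)\Big]$$
is a supermartingale with initial value at most 2. Markov's inequality gives (11).

For (12), let $n_t(s)$ and $n_t(s,a)$ count visits before time $t$. The process $\exp[\pi_b(a|s)n_t(s)/2-n_t(s,a)]$ is a supermartingale, because $1-u(1-e^{-1})\le e^{-u/2}$ for $u\in[0,1]$. Apply Markov's inequality again. ∎

Let $\mathcal G$ be the event that (11) and (12) hold for all intervals $W\subseteq[0,T_{\max})$, all states and pairs, and all
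$$\zeta\in\Big\{1,\ 1/L,\ \sqrt{\iota\kappa(x,y)/T_0}\Big\}\qquad(x\neq y).$$
It fails with probability $O(n^2T_{\max}^2e^{-\iota})$. On $\mathcal G$, the inequalities also apply to intervals chosen after seeing the trajectory.

Take $\zeta=1$ in (11) and average one of the two states against $\nu$. On $\mathcal G$ this gives
$$|W|\le2\Lambda_W(x)+4\iota\tau,\qquad\Lambda_W(x)\le2|W|+4\iota\tau. \tag{13}$$
By (12) and (13), any such interval of length at least $4(M+\iota)/\mu+4\iota\tau$ contains $M$ visits to every pair.

We also need a lower bound on the fluctuations of local time.

**Lemma 8.** There is an absolute constant $c_1>0$ such that, if $\kappa=\kappa(x,y)\ge2/\mu$, then from every initial state,
$$\Pr\Big(\Lambda_{[0,T_0)}(x)-\Lambda_{[0,T_0)}(y)\ge c_1\sqrt{\kappa T_0}\Big)\ge c_1 .$$

*Proof.* By (10),
$$X:=\psi(s_{T_0})-\psi(s_0)+\Lambda_{[0,T_0)}(x)-\Lambda_{[0,T_0)}(y)=\sum_{t<T_0}\big(\psi(s_{t+1})-p\psi(s_t)\big).$$
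This is a sum of martingale differences bounded by $\kappa$. Their conditional variances are $v(s_t)$, where
$$v=p(\psi^2)-(p\psi)^2=\big(p(\psi^2)-\psi^2\big)+\Big(2\kappa-\frac1{\nu(x)}\Big)\frac{\mathbf 1_x}{\nu(x)}-\frac1{\nu(y)}\frac{\mathbf 1_y}{\nu(y)} .$$

The first term telescopes in expectation. By (9), each expected local time is within $\tau$ of $T_0$. Also $1/\nu(x),1/\nu(y)\le\kappa/2$ and $\kappa\le2\tau$. Consequently
$$\Big|\mathbb EX^2-\Big(2\kappa-\frac1{\nu(x)}-\frac1{\nu(y)}\Big)T_0\Big|\le5\kappa\tau .$$
Since $T_0\ge10\tau$, we have $\kappa T_0/2\le\mathbb EX^2\le3\kappa T_0$ from every initial state.

As $v\ge0$, the Markov property gives $\mathbb E(\sum_{t<T_0}v(s_t))^2\le2(3\kappa T_0)^2$. The Burkholder–Rosenthal inequality [17, Theorem 2.11], for martingale differences bounded by $\kappa$, yields
$$\mathbb EX^4\le C\Big[\mathbb E\Big(\sum_{t<T_0}v(s_t)\Big)^2+\kappa^4\Big]\le C'(\kappa T_0)^2 .$$

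Since $\mathbb EX=0$, Hölder's inequality gives
$$2\,\mathbb EX_+=\mathbb E|X|\ge(\mathbb EX^2)^{3/2}/(\mathbb EX^4)^{1/2}\ge c_2\sqrt{\kappa T_0}.$$
By the Paley–Zygmund inequality for $X_+$, the event $X\ge(c_2/4)\sqrt{\kappa T_0}$ has probability bounded below by an absolute constant. Finally,
$$|\psi(s_{T_0})-\psi(s_0)|\le\kappa\le2\sqrt{\kappa T_0}/\iota\le(c_2/8)\sqrt{\kappa T_0}. \qquad∎$$

### 5.4 The delays satisfy (D)

**Lemma 9.** On $\mathcal G$, outside a further event of probability at most $n^2e^{-\iota}$, Stage 1 succeeds and:

- (a) every cell of scale $w$ has $\kappa$-diameter at most $\Delta w$;
- (b) $d(x,y)\le1+\iota^8\kappa(x,y)/\Delta$ for all $x,y$.

*Proof.* By (13), every local time in a Stage 1 window lies in $[T_0/4,3T_0]$. In particular, no state is missed.

Fix $x\ne y$, and let $A_i=\log(\Lambda(x)/\Lambda(y))$, computed in window $i$. Then $z_i(x)-z_i(y)=A_i-A_1$. Apply (11) in both directions with $\zeta=\sqrt{\iota\kappa/T_0}$. It gives $|A_i|\le9\zeta$, so
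$$\|z(x)-z(y)\|_\infty\le18\sqrt{\iota\kappa/T_0}. \tag{14}$$

Now suppose $\kappa\ge2/\mu$. Apply Lemma 8 successively to the $\iota^2$ windows, for both orders of $x$ and $y$. Outside an event of probability $2(1-c_1)^{\iota^2}\le2e^{-\iota}$, some $A_i$ is at least $(c_1/3)\sqrt{\kappa/T_0}$ and another is at most the negative of this. Therefore
$$\|z(x)-z(y)\|_\infty\ge\iota^{-1}\sqrt{\kappa/T_0}. \tag{15}$$
Take a union bound over unordered pairs of states.

For (a), suppose $x,y$ share a cell of scale $w<K$. Either $\kappa<2/\mu\le\Delta$, or (15) and the definition of $e_w$ give $\kappa\le\Delta w$. For the cell $S$, use $2\tau\le\Delta K$.

For (b), consider two points at sup-distance less than $e_w/(\iota^2+1)$. In each of the $\iota^2$ coordinates, at most one of the $\iota^2+1$ grids separates them. So some grid puts them in the same cube. By (14), this happens whenever $w\ge\iota^8\kappa/(2\Delta)$. The least power of two $w\ge1$ with this property is at most $1+\iota^8\kappa/\Delta$. If this $w$ is at least $K$, use the cell $S$ instead. Finally, $d(x,x)=1$. ∎

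A single transition can have a large expected commute distance. The next lemma shows that, under any target policy, these distances are small in total.

**Lemma 10.** Let $\bar\kappa(x,a)=\sum_yP_{xa}(y)\kappa(x,y)$. For every policy $\pi$,
$$J^\pi_{\bar\kappa}\le2\iota H/\mu+\tau .$$

*Proof.* Let $p^{\leftarrow}$ be the time reversal of $p$, with hitting times $\operatorname{hit}^{\leftarrow}$. Put $\varphi(y)=\sum_u\nu(u)\operatorname{hit}(u,y)\in[0,\tau]$. We use the classical identity
$$\operatorname{hit}^{\leftarrow}(y,x)=\operatorname{hit}(x,y)+\varphi(x)-\varphi(y). \tag{16}$$
To verify it, let $\Gamma=(I-p+\mathbf 1\nu)^{-1}-\mathbf 1\nu$. Then $\operatorname{hit}(x,y)=(\Gamma_{yy}-\Gamma_{xy})/\nu(y)$ and $\varphi(y)=\Gamma_{yy}/\nu(y)$. The corresponding matrix of the reversed chain satisfies $\Gamma^{\leftarrow}_{yx}/\nu(x)=\Gamma_{xy}/\nu(y)$. Substitution gives (16).

Hence $\operatorname{hit}^{\leftarrow}\le2\tau$, and
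$$\kappa(x,y)=\operatorname{hit}(y,x)+\operatorname{hit}^{\leftarrow}(y,x)+\varphi(y)-\varphi(x). \tag{17}$$

Fix $(x,a)$. Let $\tilde p$ be either $p$ or $p^{\leftarrow}$, and let $F(y)$ be its expected hitting time from $y$ to $x$. We claim that $P_{xa}F\le\iota/\mu$.

For $t>0$, put $f=\min\{F,t\}$. Outside $x$ we have $\tilde pf\le\min\{\tilde pF,t\}\le f$. By stationarity and $f(x)=0$,
$$\sum_{u\ne x}\nu(u)(f-\tilde pf)(u)=\nu(x)\,\tilde pf(x)\le\nu(x)\,\tilde pF(x)\le1 .$$
The kernels $p$ and $p^{\leftarrow}$ have the same Dirichlet form, so
$$\frac12\sum_{u,y}\nu(u)p(u,y)\big(f(u)-f(y)\big)^2=\sum_u\nu(u)f(u)(f-\tilde pf)(u)\le t .$$
Keep only the terms with $u=x$ on the left, and use $\nu(x)p(x,y)\ge\mu P_{xa}(y)$. This gives $P_{xa}(F\ge t)\le2/(\mu t)$. Integrating over $0<t\le2\tau$,
$$P_{xa}F\le\frac2\mu\big(1+\log\max\{1,\tau\mu\}\big)\le\frac\iota\mu ,$$
which proves the claim.

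By (17),
$$\bar\kappa(x,a)\le2\iota/\mu+P_{xa}\varphi-\varphi(x)\le2\iota/\mu+\beta\tau+\gamma P_{xa}\varphi-\varphi(x).$$
Apply $J^\pi$ and use (1) together with $\varphi\ge0$. ∎

Lemmas 9(b) and 10 give, for every policy,
$$J^\pi_{\bar d}\le H+\frac{\iota^8}{\Delta}\cdot2\iota\Theta\le2H .$$
So (D) holds.

### 5.5 The schedule is fast

**Lemma 11.** On $\mathcal G$ and the event of Lemma 9, each call to Raise occupies at most $C\iota^{14}\Theta$ of the time steps in $[0,T_{\max})$.

*Proof.* Call round $k$ at state $s$ the task $(s,k)$. For $k\ge1$, it becomes ready when the last of its prerequisites finishes. By (8), the prerequisites are $(s,k-1)$ and the tasks
$$\big(s',\,w(\lfloor k/w\rfloor-1)-1\big)$$
with nonnegative round index, where $s'$ shares a cell of scale $w$ with $s$. By Lemma 9(a), every prerequisite $(s',k')$ satisfies
$$k'<k,\qquad\kappa(s,s')\le\Delta(k-k'). \tag{18}$$

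Start from the last task to finish, and repeatedly pass to its last-finishing prerequisite. In chronological order, we obtain tasks $(x_i,k^{(i)})$, $i=1,\dots,\omega$, with
$$0=k^{(1)}<\dots<k^{(\omega)}<K .$$
Their completion times divide the call into consecutive intervals $W_1,\dots,W_\omega$. Throughout $W_i$, the state $x_i$ is ready for round $k^{(i)}$. The action that completes this round is therefore taken only $m\ell_{k^{(i)}}$ times in $W_i$.

Intersect all these intervals with $[0,T_{\max})$. By (12) and $m\ge\iota$,
$$\sum_i\Lambda_{W_i}(x_i)\le\sum_i\frac{4m\ell_{k^{(i)}}}{\mu}\le\frac{4mKL}{\mu}. \tag{19}$$

These local times are measured at different states. We convert them to a local time at $x_1$ by merging intervals along a binary tree.

For a set $A$ of consecutive indices, let $f(A)$ be the local time of $x_{\min A}$ in $\bigcup_{i\in A}W_i$. Split $A$ into an earlier part $A'$ and a later part $A''$. Use (11) with $\zeta=1/L$ on the later part, together with (18) and the triangle inequality for $\kappa$:
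$$f(A)\le f(A')+(1+1/L)f(A'')+2\iota L\Delta\big(k^{(\max A)}-k^{(\min A)}\big).$$

Since $\omega\le2^L$, repeated halving reaches singletons within $L$ levels. At each level, the last terms sum to at most $2\iota L\Delta K$. By (19) and $(1+1/L)^L\le e$,
$$f(\{1,\dots,\omega\})\le e\Big(\frac{4mKL}\mu+2\iota L^2\Delta K\Big)\le C\iota^{14}\Theta .$$
By (13), the number of time steps is at most twice this quantity plus $4\iota\tau$. ∎

### 5.6 Proof of Theorem 1

Condition on the history before an attempt. We use the events of Lemma 6 in every attempt. In an adequate attempt we also use $\mathcal G$ and the event of Lemma 9. Their total failure probability is
$$O\big(nK\iota+n^2T_{\max}^2\big)e^{-\iota}\le e^{-\iota/2}\le\frac\delta{2\Theta}.$$
The sum over attempts is at most $\delta$. Assume that none of these events fails.

**Any returned answer is correct.** Whatever the budget, Lemma 6(a) gives $V\ge V^*$ and $V'\ge H-V^\pi$. If the test in Stage 3 passes, then
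$$V-\varepsilon\le H-V'\le V^\pi\le V^*\le V .$$

**An adequate attempt returns an answer.** Condition (D) holds, so
$$V\le V^\pi+\varepsilon/2,\qquad V'\le H-V^\pi+\varepsilon/2 .$$
The test therefore passes, provided that the time limit is not reached.

Stage 1 takes $O(\iota^4\Theta)$ transitions. Stages 2 and 3 have $O(\iota)$ phases in total. Since $\operatorname{sp}(H-V^\pi)\le\operatorname{sp}(V^*)+\varepsilon/2$, step 1 of each phase needs $O(\iota N)$ samples per pair. By (12) and (13), it occupies $O(\iota\Theta)$ steps before the time limit. Lemma 11 bounds the calls to Raise. The whole attempt thus occupies at most $C\iota^{15}\Theta<T_{\max}$ steps of $[0,T_{\max})$, so it finishes before the limit.

The first adequate budget is at most $2(N/\mu+\tau)$. Summing the time limits up to that budget gives $\tilde O(N/\mu+\tau)$ transitions. The time and memory bounds follow from Section 5.2 and $n\le1/\mu$. ∎

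## 6. Average reward: proof of Corollary 3

We use the standard reduction to discounting [11, 12], with a doubling rule in the spirit of [13].

The optimal gain $\rho^*$ and bias $h^*$ satisfy $\rho^*+h^*=\max_a(r+Ph^*)$. Normalize so that $0\le h^*\le\sigma$, and put $U=\rho^*H+h^*$. The discounted Bellman operator maps $U$ to a vector between $U-\beta\sigma$ and $U$. Hence $U-\sigma\le V^*\le U$. In particular, $\operatorname{sp}(V^*)\le2\sigma$ for every discount factor.

The gain of a policy is $\rho^\pi=\beta P^{\pi,\infty}V^\pi$, where $P^{\pi,\infty}$ is the Cesàro limit of its transition matrix. Therefore
$$\beta\min V^\pi\le\rho^\pi\le\beta\max V^\pi .$$

For $\hat\sigma=1,2,4,\dots$, set $H=4\hat\sigma/\varepsilon$ and compute a $\hat\sigma$-solution $(V,\pi)$ with failure probability $\delta/(2\hat\sigma)$. Stop when $\operatorname{sp}(V)\le3\hat\sigma$. With probability at least $1-\delta$ all calls succeed. On stopping,
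$$\rho^*-\rho^\pi\le\beta\max V-\beta(\min V-\hat\sigma)\le4\beta\hat\sigma=\varepsilon .$$

Since $\operatorname{sp}(V)\le2\sigma+\hat\sigma$, the procedure stops no later than the first $\hat\sigma\ge\sigma$. There are $O(\log2\sigma)$ calls, and each has
$$N\le16(1+2\sigma+\hat\sigma)/\varepsilon^2=O(\sigma/\varepsilon^2).$$
Theorems 1 and 2(a) complete the proof. ∎

## 7. Both terms in Theorem 1 are necessary

For completeness we give the standard two-point arguments (compare [5, 16]).

**Proposition 12.** Let $H\ge2$, $0<\varepsilon\le H/80$, $0<\mu_0\le1/16$ and $\tau_0\ge2H$. Suppose an algorithm with unrestricted memory uses $T$ transitions and returns an $\varepsilon$-optimal policy with probability at least $3/4$ on every instance with $\mu\ge\mu_0$ and $\tau\le\tau_0$. Then
$$T=\Omega\Big(\frac{H^3}{\mu_0\varepsilon^2}+\tau_0\Big).$$
The same holds for estimating $V^*$ within $\varepsilon$.

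*Proof.* Both constructions have states 0 and 1, with one action at state 0 and two at state 1.

*First term.* The reward equals the state. State 0 is left with probability $\beta$. At state 1, the first action leaves with probability $\beta$. The second leaves with probability $\beta(1+x)$ in one instance and $\beta(1-x)$ in the other, where $x=40\varepsilon/H\le1/2$. The behavior policy chooses the second action with probability $4\mu_0$. Both instances have $\mu\ge\mu_0$ and $\tau\le2H$.

A policy that leaves state 1 with probability $\beta y$ has value $(1+\gamma)H/(1+\gamma+\gamma y)$ there. For $y\in[1/2,3/2]$, the derivative of this expression has magnitude greater than $H/17$. So the optimal values of the two instances differ by more than $2\varepsilon$, and no policy is $\varepsilon$-optimal in both.

Each use of the second action contributes $O(\beta x^2)$ to the Kullback–Leibler divergence, and the expected number of uses is at most $4\mu_0T$. Pinsker's inequality gives $T=\Omega(H/(\mu_0x^2))$.

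*Second term.* The state switches with probability $1/\tau_0$ regardless of the action, and the behavior policy is uniform. Thus $\mu=1/4$ and $\tau=\tau_0$. State 0 has reward 0. The rewards at state 1 are $(1/2,1)$ in one instance and $(1/2,0)$ in the other.

The optimal values at state 1 differ by at least $H/3$, and the wrong action loses at least $H/3$. Starting from state 0, the two instances produce identical observations until state 1 is reached. Their total variation distance is at most $T/\tau_0$, so $T\ge\tau_0/2$. ∎

## 8. Scope

We have not optimized the logarithmic factors, and those in Theorem 1 are large. The proof uses the structure of an MDP in (4), where past slacks must be nonnegative for every action. It therefore does not cover two-player stochastic games or the general sup-norm contractions of [1].
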